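# Regularity of the contact line for liquids in stable equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a liquid in a smooth container, described by a set of finite perimeter that is a stable critical point, and not necessarily a minimiser, of the Gauss free energy. Bellettini showed that in $\mathbb R^3$ the liquid-vapour interface is smoothly embedded away from the container. We prove that it is smoothly embedded up to the container, which it meets along smooth curves at the angle given by Young's law. Nothing is assumed about the size or regularity of the contact set. The result follows from a boundary counterpart of Wickramasekera's interior regularity theory, valid in every dimension, for every contact angle, and in Riemannian containers. For a right angle this gives regularity outside a set of codimension $7$ for stable free-boundary integral varifolds without classical singularities, answering a question of Bellettini, Li, Parise and Sarnataro.

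## 1 Introduction

Let a liquid occupy a region $E$ in a container $\Omega\subset\mathbb R^3$ with smooth wall $S=\partial\Omega$. In the capillary model of Gauss (see [Fi]), $E$ is a Caccioppoli set of fixed volume with free energy
$$\mathcal F(E)=\mathcal H^2(\partial^*E\cap\Omega)+\sigma\,\mathcal H^2(\partial^*E\cap S)+\int_E g ,$$
where $\sigma\in(-1,1)$ and $g$ is a potential. The interface of a smooth critical point meets the wall at the angle $\theta$ with $\cos\theta=-\sigma$. This is Young's law. It presupposes a regular contact line.

For minimisers, the regularity of the contact line is a theorem of Taylor [Ta]; see [DM], [CEL] for higher dimensions. An observable equilibrium, however, need only be stable. Bellettini [Be1] formulated a notion of stable equilibrium for Caccioppoli sets and, building on [BW], proved that the interface is smoothly embedded inside $\Omega$. He left the junction with the wall aside. There the interface might a priori accumulate on a large closed set, with infinitely many sheets or necks. We show that this does not happen. (The precise statement is Theorem 1 in Section 2.)

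**Theorem.** *Let $g$ be analytic and let $E$ be stationary and stable for $\mathcal F$ under volume-preserving deformations. Then the closure of $\partial^*E\cap\Omega$ is a smoothly embedded surface-with-boundary. It meets the wall exactly along its boundary, where Young's law holds.*

Informally, stationarity and stability are required for:

(i) ambient deformations that slide along the wall;

(ii) the interior coalescence and break-up deformations of [Be1];

(iii) the growth of a small bridge of liquid or vapour on the wall, but only at points where the interface is already known to have one of three explicit, piecewise regular structures.

The main work is a theorem in all dimensions (Theorem 2). Its only structural hypothesis at the wall is the absence of *edges*, which are finite unions of $C^{1,\gamma}$ sheets with a common boundary along which Young's law fails. This hypothesis is also necessary.

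The closest earlier results are those of Wang and Zhang [WZ], for stable minimal capillary hypersurfaces in a half-space, and of Bellettini, Li, Parise and Sarnataro [BLPS], for stable free-boundary minimal hypersurfaces. Both are boundary versions of the Schoen–Simon theory [SS]. They assume that the singular set of the $n$-dimensional hypersurface has zero, respectively locally finite, $\mathcal H^{n-2}$-measure. Thus almost all of the contact set is assumed to be smooth already. We remove this assumption, as Wickramasekera [Wi] did in the interior.

The paper [BLPS] asks for a free-boundary counterpart of [Wi], and Theorem 3 provides the regularity statement. Other boundary results without minimality concern varifolds close to a half-hyperplane of multiplicity one ([GJ], [DEGL], [Wa]), or use an almost minimising property ([LZZ]).

### 1.1 Heuristic outline

As in [Wi], we argue by induction on the density. The tangent cones that matter are *cylinders*, that is, unions of half-hyperplanes with a common axis in the wall. Some of the half-hyperplanes may lie in the wall, and all may have multiplicity.

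*Cylinders that violate Young's law.* Near such a cylinder, stability forces points of high density all along the axis. We then prove a decay estimate, which produces an edge and hence a contradiction. This plan is that of the minimum distance theorem in [Wi], and the estimates descend from Simon's work [Si]; see also [DHMSS] for cylinders with multiplicity. Here the quantity that decays is the excess of the density ratio over the density, and the axis is found by cone splitting in the spirit of [NV]. If this excess is $\varepsilon^2$, the interface stays close to one fixed cylinder down to scale $\varepsilon$. What happens below scale $\varepsilon^{3/4}$ then contributes only $o(\varepsilon^2)$. For this reason multiplicities cause no difficulty.

*The remaining cylinders.* Stability cannot be applied directly, because the singular set may be large. We apply it to blow-up limits, whose singular sets are small by induction. For this we use the De Giorgi iteration of [Be2], with the tilt function and truncation of [WZ]. It follows that the correct angle is attained continuously outside a negligible set. This makes each sheet stationary on its own, and the sheets can then be treated one at a time.

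## 2 Variational hypotheses and main results

### 2.1 Interfaces and ambient deformations

Let $\overline\Omega$ be a smooth Riemannian manifold of dimension $n+1\ge3$, not necessarily complete, with interior $\Omega$ and boundary $S$ (the *wall*). Let $d$ be the distance to $S$. Fix $h\in C^\infty(\overline\Omega)$ and $\sigma\in(-1,1)$, and put $\beta=\cos\theta=-\sigma$ with $\theta\in(0,\pi)$. We write $D$ for the ambient gradient, $\nabla$ for the gradient along a hypersurface $M$, and $|M|$ for the associated varifold.

**Definition 1.** An *interface* is a triple $(M,E,m)$ with the following properties.

1. $M$ is a smooth hypersurface with unit normal $\nu$ and $\operatorname{div}_M\nu=-h$. It is properly immersed in $\Omega\setminus\Sigma_0$, where $\Sigma_0$ is closed in $\Omega$ and $\mathcal H^{n-2}(\Sigma_0)=0$. Its area is finite on compact subsets of $\overline\Omega$.
2. Near each point of $\Omega\setminus\Sigma_0$, $M$ consists of finitely many graphs $u_1\le\dots\le u_j$. The (possibly empty) layers that they determine lie alternately in the set $E\subset\Omega$ and in its complement, and $\nu$ points out of the layers of $E$.
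3. $m:S\to\{0,1,2,\dots\}$ is locally integrable, and $m\equiv0$ unless $\sigma=0$.

The graphs may touch or coincide. We glue them into the manifold $M$ according to their order, and we take $\Sigma_0$ as small as possible. The function $m$ counts sheets lying in the wall and is needed only for Theorem 3.

Put $\mathbf M=|M|+m|S|$, and let $W\subset S$ be the trace of $E$. The interface is *stationary* if
$$\int\operatorname{div}X\,d\mathbf M+\sigma\int_W\operatorname{div}_SX+\int_Mh\,X\cdot\nu=0 \tag{2.1}$$
for every compactly supported $C^1$ field $X$ tangent to $S$. We distinguish three kinds of points $p\in S$.

* **Young point.** Near $p$ we have $m=0$, and $M$ consists of finitely many sheets, at least one. Their closures are smooth half-discs through $p$ with boundary in $S$, along which $\nu\cdot Dd=\cos\theta$ (Young's law).
* **Grazing point.** Near $p$, $\mathbf M$ is the sum of finitely many, possibly zero, graphs over $S$. These are graphs of ordered non-negative $W^{2,2n}$ (hence $C^{1,1/2}$) functions vanishing at $p$. If $m=0$, the functions are positive a.e., and so smooth by elliptic regularity.
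* **Edge.** Near $p$, $\mathbf M$ is a finite sum of $C^{1,\gamma}$ half-discs, for some $\gamma>0$, with a common boundary $T\subset S$ containing $p$, and all points outside $T$ are regular. At $p$, at least one half-disc is transversal to $S$ and at least one violates Young's law.

Here the *regular* points are the points of $\Omega\setminus\Sigma_0$, the Young points and the grazing points. They form an open set. All other points are *singular*.

Let $\partial M$ denote the boundaries of the half-discs at Young points. Let $\eta$ be the outer conormal, $\bar\nu$ the unit normal to $\partial M$ in $S$, and $A=\nabla\nu$. The interface is *stable* if the second variation (see [RS])
$$\mathcal Q(f)=\int_M|\nabla f|^2-\big(|A|^2+\operatorname{Ric}(\nu,\nu)-D_\nu h\big)f^2-\int_{\partial M}\Big(\cot\theta\,A(\eta,\eta)+\frac{\mathrm{II}_S(\bar\nu,\bar\nu)}{\sin\theta}\Big)f^2$$
is non-negative for all Lipschitz $f$ with compact support in $M\cup\partial M$. This concerns only the part of the interface known to be smooth. A priori $\partial M$ may be empty.

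### 2.2 Non-ambient deformations at the wall

Ambient deformations cannot enforce Young's law. In a half-space, take two half-planes issuing from a line of the wall at angles $\alpha$ and $\pi-\alpha$, and let $E$ be the wedge between them. Each of the two outer wedges minimises the energy with adhesion coefficient $-\cos\alpha$, and their total wetted area is unchanged by an ambient deformation. Hence $E$ is stationary and stable under ambient deformations, for every $\sigma$.

For $n=2$ and $m=0$ we therefore allow one more deformation, at three structures (the letters continue the list in [Be1]):

**(c)** an edge;

**(d)** a Young point with at least two sheets;

**(e)** a grazing point with at least one sheet.

In each case the tangent half-planes at the point $p$ share a line. Take Fermi coordinates at $p$ with this line as second axis, and a box $P=[-1,1]\times[-\ell,\ell]\times[0,a]$. A *bridging deformation* at $p$ is
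$$E_t=\Psi_t(E\cup tP)\qquad\text{or}\qquad E_t=\Psi_t(E\setminus tP),\qquad t\ge0 .$$
Here $\Psi_t$ restores the volume, by flowing for a time $O(t^3)$ along a fixed field supported away from $p$. Thus a small bridge grows at bounded speed, and causes coalescence, break-up, wetting or drying.

**Definition 2.** Let $\Omega\subset\mathbb R^3$ be open with smooth boundary, and let $E\subset\Omega$ be a Caccioppoli set in $\mathbb R^3$. We say that $E$ is in *stable equilibrium* if the following hold.

(i) The first variation of $\mathcal F$ vanishes, and the second is non-negative, along every compactly supported family of diffeomorphisms of $\overline\Omega$ that preserves the volume of $E$.

(ii) Inside $\Omega$, the coalescence and break-up condition of [Be1, Definition 6(ii)] holds.

(iii) At every point of type (c), (d) or (e), every bridging deformation satisfies $\limsup_{t\to0^+}t^{-2}(\mathcal F(E_t)-\mathcal F(E))\ge0$.

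In (i) there is a single volume constraint, as is appropriate for one body of liquid. Volume-constrained local minimisers satisfy all three conditions.

### 2.3 Statements

**Theorem 1.** *Let $g\in C^\infty(\overline\Omega)$ be analytic in $\Omega\subset\mathbb R^3$, and let $E$ be in stable equilibrium. Then $\overline{\partial^*E\cap\Omega}$ is a smooth properly embedded surface-with-boundary. Its boundary is its intersection with $S$, and Young's law holds there.*

Analyticity and (ii) enter only through [Be1, Theorem 2]. That theorem shows that under (i) and (ii) the set $\overline{\partial^*E}\cap\Omega$ is a smoothly embedded surface.

In general dimension, put $n_*=7$ if $|\theta-90^\circ|<4.5^\circ$, and $n_*=5$ otherwise. A set of negative dimension is understood to be empty.

**Theorem 2.** *Let an interface be stationary and stable, and have no edges. Then its singular set in the wall has Hausdorff dimension at most $n-n_*$. In particular, this set is empty for every contact angle if $n+1\le5$.*

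Edges are singular and come in $(n-1)$-dimensional families, so they must be excluded. We prove the bound $n-3$ directly. The improvement to $n-n_*$ uses [WZ, Theorem 1.16]: *for $3\le j<n_*$, a stable minimal capillary cone of dimension $j$ in a half-space of $\mathbb R^{j+1}$, with contact angle $\theta$ and smooth away from the vertex, is flat.*

Classical singularities of a varifold in $\Omega$ are defined as in [Wi]: the support is locally a union of three or more $C^{1,\gamma}$ half-discs that meet only along their common boundary. We call $p\in S$ a *classical singularity* if the varifold is, near $p$, a finite sum of $C^{1,\gamma}$ half-discs with a common boundary in $S$ through $p$, two of which have different tangent hyperplanes at $p$.

**Theorem 3.** *Let $\mathbf M$ be an integral $n$-varifold in $\overline\Omega$ that is stationary for fields tangent to $S$ and has no classical singularities. Consider the part of its support that is locally a smooth embedded hypersurface in $\Omega$, or a smooth half-disc orthogonal to $S$. Assume that $\mathcal Q\ge0$ (with $h=0$, $\theta=\pi/2$) on its two-sided open subsets.*

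*Then, outside a closed set of dimension at most $n-7$, $\mathbf M$ is locally one of the following:*

* *a multiple of a smooth embedded minimal disc in $\Omega$;*
* *a multiple of a smooth embedded minimal half-disc orthogonal to $S$;*
* *a sum of ordered $W^{2,2n}$ graphs over $S$, minimal where they leave $S$.*

*If $\|\mathbf M\|(S)=0$, the support is a smooth embedded free-boundary minimal hypersurface outside that set, whose interior may touch $S$ tangentially.*

Half of the Simons cone shows that $n-7$ is optimal.

*Summary of the proof.* Sections 3 and 4 collect consequences of the first and second variation. Section 5 sets up the induction. Sections 6 and 7 rule out the cylinders that violate Young's law, and Section 8 proves regularity near the others. The three theorems are deduced in Section 9.

## 3 Monotonicity at the wall

We work in Fermi coordinates, so that $\overline\Omega=\{x_{n+1}\ge0\}$ locally and $d=x_{n+1}$. The metric is $\mathsf g$. The small number $\Lambda$ bounds $\|\mathsf g-\delta\|_{C^2}+\|h\|_{C^1}$ on the bounded region under consideration. Balls are Euclidean. In this section and in Section 7, so are areas and normals.

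The wall is itself stationary for tangential fields, so we may work with the positive varifold
$$V=\mathbf M+(1+\sigma\chi_W)|S| .$$
For $p\in S$, let $V_{p,r}$ and $M_{p,r}$ be the images under $x\mapsto\mathsf g(p)^{1/2}(x-p)/r$. The rescaled interface has $C\Lambda r$ in place of $\Lambda$. By (2.1), for tangential $X$,
$$\Big|\int\operatorname{div}X\,dV_{p,r}\Big|\le C\Lambda r\int\big(|X|+|x||DX|\big)\,d\|V_{p,r}\|. \tag{3.1}$$
Taking $X=\psi x$ with $\psi\in C^1_c$ gives
$$r\frac{d}{dr}\int\psi\,d\|V_{p,r}\|=-\int_{M_{p,r}}(x\cdot\nu)(D\psi\cdot\nu)+O(\Lambda r). \tag{3.2}$$

Let $\Phi=c_n(1-|x|^2)_+^3$ have integral $1$ over $S$, and put $\Theta(p,r)=\int\Phi\,d\|V_{p,r}\|$. For $\psi=\Phi$ the first term on the right of (3.2) is non-negative, and the error is at most $C\Lambda r((n+1)\Theta+r\partial_r\Theta)$. So $\Theta(p,r)$ stays bounded as $r\to0$, and $\Theta(p,r)+C\Lambda r$ is non-decreasing. Together with the interior monotonicity formula [Al1], this gives $\|V\|(B_r)\le Cr^n$ for all small balls.

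The density $\Theta(p)=\lim_{r\to0}\Theta(p,r)$ is upper semicontinuous, also along convergent sequences of interfaces. Integrating (3.2) gives
$$\int_{M\cap B_r(p)}\big((x-p)\cdot\nu\big)^2\le Cr^{n+2}\big(\Theta(p,4r)-\Theta(p)+C\Lambda r\big). \tag{3.3}$$
Finally, testing (2.1) with $\zeta\min(d,t)Dd$, for a cut-off function $\zeta$, gives
$$\int_{M\cap B_r(p)\cap\{d<t\}}|\nabla d|^2\le C\,t\,r^{n-1}. \tag{3.4}$$

A *flattening sequence* is a sequence of stationary interfaces such that:

* their domains exhaust the closed half-space, and their masses are locally bounded;
* $\mathsf g_k\to\delta$ and $h_k\to0$ in $C^\infty_{\rm loc}$;
* they are stable for test functions supported in $\Omega$.

If $V_k$ is flattening, so is $(V_k)_{p_k,r_k}$ for bounded $p_k$ and $r_k$.

A limit $V$ of a flattening sequence is stationary for tangential fields, and is integral in $\Omega$ by [Al1]. On $S$ its weight is a bounded multiple of $\mathcal H^n$, and its planes are tangent to $S$ by (3.4). Thus $V$ is determined by $\|V\|$, and its double across $S$ is stationary. The usual consequences of monotonicity therefore hold. Tangent cones exist and are again limits of flattening sequences. The wall points of a cone that have the density of the vertex form a subspace, its *spine*, along which the cone is invariant.

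## 4 Tilt estimates by second variation

The method of this section is that of [Be2] and [WZ]. We give the proofs because we need to allow for curvature and for $h$.

Let $e_1,\dots,e_n,e_{n+1}=Dd$ be the orthonormalised coordinate frame. Put $\nu_j=\nu\cdot e_j$ and $\nu''=(\nu_2,\dots,\nu_n)$. For a small $\kappa=\kappa(n,\sigma)\in(0,1]$ define
$$F_0=(1-\nu_{n+1}^2)^{1/2},\qquad F_1=\big(|\nu''|^2+\kappa(\nu_{n+1}-\beta)^2\big)^{1/2}.$$

**Lemma 4.1.** *Let $F$ be $F_0$ or $F_1$, viewed as a function on the unit sphere. There is $c>0$ such that, wherever $F(\nu)>0$,*
$$\operatorname{tr}\big((\nabla^2F+F\,\mathrm{Id})A^2\big)\ge c|A|^2$$
*for all symmetric trace-free $A$ on $\nu^\perp$.*

*Proof.* Write $F=|U|$, where $U=B\nu-b$ with $B$ diagonal. The left side, multiplied by $F$, equals
$$\operatorname{tr}(QA^2)-(b\cdot U)|A|^2,\qquad Q(v)=|Bv|^2-F^{-2}(U\cdot Bv)^2 .$$
In an orthonormal basis $v_i$ of $\nu^\perp$, put $a_i=|Av_i|^2$. Since $A$ is symmetric and trace-free, for each $\delta>0$ we have
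$$|A|^2\le(2+\delta)a_2+C_\delta\sum_{i\ge3}a_i .$$
For $F_0$ we have $b=0$, and $Q$ has eigenvalues $0,1,\dots,1$ on $\nu^\perp$. This proves the first case.

For $F_1$ write $\nu''=ae$, where $e$ is a unit vector in the span of $e_2,\dots,e_n$, and put $s=\nu_{n+1}-\beta$. The $n-2$ directions of that span orthogonal to $e$ are eigenvectors of $Q$ with eigenvalue $1$. On the complementary plane in $\nu^\perp$,
$$Q(v)=\kappa F^{-2}\big((ae_{n+1}-se)\cdot v\big)^2 .$$
The vector $ae_{n+1}-se$ has $\nu$-component $a\beta$. So the remaining eigenvalues are $0$ and $\kappa F^{-2}(a^2\sin^2\theta+s^2)\ge\mu:=\kappa\sin^2\theta$. If $\kappa C_\delta\le1$, it follows that $\operatorname{tr}(QA^2)\ge\mu|A|^2/(2+\delta)$.

On the other hand, $b\cdot U=\kappa\beta s\le\mu|\beta|/(1+|\beta|)$. Since $|\beta|/(1+|\beta|)<1/2$, it suffices to choose first $\delta$ and then $\kappa$ small. ∎

**Lemma 4.2.** *Let $F$ be $F_0$ or $F_1$. Let $M$ be stable in $B_1$, with area at most $Cr^n$ in balls of radius $r$. Suppose that, outside a closed $\mathcal H^{n-2}$-null set, every point of $\overline M\cap B_1$ is a regular interior point, a Young point or, only if $F=F_0$, a grazing point. For each small $\tau>0$ there are $\varepsilon$ and $C_\tau$, depending only on $n,\sigma,\tau$, such that if $\Lambda\le\varepsilon$ then:*

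(a) $\int_{M\cap B_{1/2}\cap\{F>\tau\}}|A|^2\le C_\tau\,\mathcal H^n(M\cap B_1)$;

(b) *if $\int_{M\cap B_1}F^2\le\varepsilon$, then $F\le\tau$ on $M\cap B_{1/2}$.*

*The same holds in a ball without wall, for any rotation of the frame.*

*Proof.* Let $\mathcal L=\Delta+|A|^2$, $w=1-\beta\nu_{n+1}$ and $\mathfrak q=\cot\theta\,A(\eta,\eta)$. Put
$$G=\frac{F+\sqrt\Lambda\,d}{w},\qquad u=w(G-t)_+,\qquad t\in[\tau/8,\tau/4].$$
(Omit the term $\sqrt\Lambda\,d$ if there is no wall.) On $\{u>0\}$, $F$ is bounded below in terms of $\tau$. By the Codazzi equations,
$$\nabla\nu_j=Ae_j^\top+O(\Lambda),\qquad\mathcal L\nu_j=O(\Lambda(1+|A|)).$$
Also $\mathcal L1=|A|^2$, $\mathcal Ld\ge-C\Lambda$ and $\operatorname{tr}A=O(\Lambda)$. For small $\tau$, and then small $\Lambda$, Lemma 4.1 gives
$$\mathcal Lu\ge\tfrac c2|A|^2-1\quad\text{on }\{u>0\}.$$

Differentiating $\nu_{n+1}=\beta$ along $\partial M$ shows that $A(\eta,v)=O(\Lambda)$ for unit vectors $v$ tangent to $\partial M$. Moreover $\eta_j=\cot\theta\,\nu_j$ for $j\le n$, and $\eta_{n+1}=-\sin\theta$. Hence $\partial_\eta F=\mathfrak qF+O(\Lambda)$ and $\partial_\eta w=\mathfrak qw+O(\Lambda)$. Therefore
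$$\partial_\eta u-\mathfrak qu\le-\tfrac12\sqrt\Lambda\sin\theta\quad\text{on }\partial M\cap\{u>0\}.$$
This absorbs the remaining boundary term of $\mathcal Q$.

The function $u$ vanishes near grazing points. So we may test stability with $u\zeta$, where $\zeta$ vanishes near the exceptional set. Integrating by parts gives
$$\int u|A|^2\zeta^2\le C\int_{\{u>0\}}|\nabla\zeta|^2+\zeta^2. \tag{4.1}$$
The exceptional set has zero capacity by the area bound, so (4.1) holds for all $\zeta\in C^1_c(B_1)$. This proves (a).

For (b), note that $|\nabla G|\le C(1+|A|)$. So (4.1) gives, for $t<t'\le\tau/4$,
$$\int_{\{G>t'\}}|\nabla G|^2\zeta^2\le\frac C{t'-t}\int_{\{G>t\}}|\nabla\zeta|^2+\zeta^2 .$$
The Sobolev inequality $\|f\|_{n/(n-1)}\le C\int_M(|\nabla f|+|f|)$ of [MS], [HS] holds even if $f\neq0$ on $\partial M$. Indeed, the divergence theorem for $|f|\nabla d$ bounds $\int_{\partial M}|f|$ by its right side.

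Let $t_j=\frac\tau4(1-2^{-j-1})$ and $r_j=\frac12+2^{-j-1}$. Let $a_j$ be the area of $\{G>t_j\}\cap B_{r_j}$. Apply the Sobolev inequality to $(G-t')_+\zeta$, where $t'=(t_j+t_{j+1})/2$ and $\zeta$ cuts off between $B_{r_{j+1}}$ and $B_{r_j}$. With the Cauchy–Schwarz inequality this gives
$$a_{j+1}^{(n-1)/n}\le C_\tau^{j+1}a_j .$$
Since $a_0\le C_\tau\varepsilon$, we get $a_j\to0$ when $\varepsilon$ is small. Hence $G\le\tau/4$ in $B_{1/2}$. ∎

We also need the interior theory of [SS], [BW] in the following form.

**Proposition 4.3.** *Let $M_k$ be stable interfaces in an open set without wall, with locally bounded areas, and with $\mathsf g_k\to\delta$ and $h_k\to0$ smoothly. The support of any varifold limit is a smooth embedded minimal hypersurface outside a closed set of dimension at most $n-7$. Near each smooth point of the support, $M_k$ has no singular points for large $k$ and its sheets converge smoothly.*

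We recall why the argument of [SS] applies to our interfaces. If the limit is a hyperplane, Lemma 4.2(b) makes the tilt uniformly small. The complement of the projection of $\Sigma_0$ is connected, so over it $M_k$ consists of a fixed number of ordered graphs of small slope. These extend as Lipschitz, hence smooth, solutions. If the limit is a union of half-hyperplanes with a common boundary, Lemma 4.2(a) and the slicing argument of [SS] (repeated in Lemma 6.1) show that it is a hyperplane, because ordered sheets cannot cross. Dimension reduction and Simons' theorem give the rest.

**Corollary 4.4.** *Given an area bound and $\delta>0$, there is $\tau>0$ with the following property. Let $M$ be stable in a unit ball without wall, with $\Lambda\le\tau$ and $\int_MF^2\le\tau$, where $F$ is $F_0$ or $F_1$. Then in the concentric ball of radius $1/2$, $M$ is smooth and $|A|+F\le\delta$.*

*Proof.* In a limit with $\tau\to0$, the normal takes finitely many values. Since the singular set is small, the limit is a union of disjoint pieces of hyperplanes. By Proposition 4.3 the convergence is smooth. ∎

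## 5 Cylinders and the inductive scheme

A *cylinder* is a limit $\mathbf C$ of a flattening sequence that is invariant under dilations, and under translations along an $(n-1)$-dimensional subspace $L\subset S$. We use coordinates
$$x=(x_1,y,x_{n+1}),\qquad z=(x_1,0,x_{n+1})=\rho\,(\cos\varphi,0,\sin\varphi),\qquad L=\{z=0\}.$$

**Lemma 5.1.** *Let a flattening sequence converge to a cylinder in a ball centred on $L$. In that ball, $\mathbf M_k$ converges to a sum of $N$ half-hyperplanes $\{\varphi=\alpha_i\}$, with $0\le\alpha_1\le\dots\le\alpha_N\le\pi$. On the two sides of $L$, $\sigma\chi_{W_k}\to\sigma\chi_\pm$ in $L^1_{\rm loc}$, with $\chi_\pm\in\{0,1\}$. Hence the densities of cylinders,*
$$1+\tfrac12(N+\sigma\chi_++\sigma\chi_-),$$
*form a locally finite set.*

*Proof.* In $\Omega$ the claim follows from integrality. Near a point of $S\setminus L$, the hypersurfaces $M_k$ approach the wall uniformly, and $\int|\nabla d|^2\to0$ by (3.4).

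For $x'\in S$, let $N_k(x')$ be $m_k(x')$ plus the number of nearby points of $M_k$ above $x'$. Put $f_k=1+N_k+\sigma\chi_{W_k}$. The area formula and (3.1) give
$$\Big|\int_Sf_k\operatorname{div}X\Big|\le o(1)\|X\|_{C^1}$$
for compactly supported fields $X$ on $S$. Allard's strong constancy lemma [Al2, 1.(4)] says that non-negative functions bounded in $L^1$ with this property subconverge in $L^1_{\rm loc}$ to a constant.

That constant is the weight of the cylinder. It lies in the discrete set of values of the $f_k$, and each such value determines $N_k$ and $\sigma\chi_{W_k}$. ∎

A cylinder is *flat* if it is contained in $S$. It is a *Young cylinder* if $N\ge1$, no half-hyperplane lies in $S$, and $\nu_{n+1}\to\cos\theta$ on every sheet. This does not depend on the sequence. For $\sigma=0$ orientations play no role, and for $\sigma\ne0$ they are determined by $\chi_\pm$ and by alternation.

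If $N=1$, alternation and stationarity show that the cylinder is Young, with density
$$\Theta_1=(3+\sigma)/2 .$$
Cylinders with $N\ge2$ have larger density. In particular, every Young point has density at least $\Theta_1$.

**Lemma 5.2.** *A conical limit of a flattening sequence whose spine has dimension at least $n-2$ is a cylinder. For a member or a limit of a flattening sequence, the wall points at which no tangent cone is a cylinder form a set of dimension at most $n-3$.*

*Proof.* By Proposition 4.3, such a cone is smooth in $\Omega$. Its cross-section is therefore the cone over disjoint half great circles in an open hemisphere. Being disjoint, these share their endpoints. The weight on the wall is constant on each side of the resulting axis, by the constancy theorem.

The second claim follows from Almgren's stratification theorem (see [Wh]): the points at which all tangent cones have spines of dimension at most $j$ form a set of dimension at most $j$. ∎

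An interface is *stable below $\Theta_0$* if $\mathcal Q(f)\ge0$ whenever the support of $f$ meets $\partial M$ only at points of density less than $\Theta_0$. Our main task is to prove the following.

**Proposition 5.3.** *Let a flattening sequence have no edges, be stable below $\Theta_0$, and converge to a cylinder $\mathbf C$ of density $\Theta_0$. Then $\mathbf C$ is flat or Young. Moreover, on each bounded set and for large $k$:*

* *in the flat case, $\mathbf M_k$ is a sum of ordered graphs over $S$ that tend to $0$ in $W^{2,2n}$, and $\sigma\chi_{W_k}$ is constant;*
* *in the Young case, $\mathbf M_k$ is a sum of smooth half-discs that satisfy Young's law and converge smoothly.*

We refer to either conclusion, and to smooth interior convergence, as *convergence by sheets*.

By Lemma 5.1 we may argue by induction on the density. **In Sections 6–8 we fix $\Theta_0$ and assume the proposition for all smaller densities.** A flattening sequence is *admissible* if it has no edges and is stable below $\Theta_0$. The inductive hypothesis has two consequences.

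**(R1)** A member of an admissible sequence is regular at every wall point where some tangent cone is a cylinder of density less than $\Theta_0$.

**(R2)** If the limit of an admissible sequence has such a tangent cone at $p$, then the convergence is by sheets near $p$.

To see (R2), let $r_j$ be the scales that give the tangent cone. For some $j$, and all large $k$, $(V_k)_{p,r_j}$ must have the graphical description of Proposition 5.3 in $B_1$, with uniform bounds. Otherwise a diagonal sequence would contradict the proposition. Elliptic estimates then give the convergence.

## 6 Ruling out gaps by second variation

**Lemma 6.1.** *Let a flattening sequence converge to a non-flat cylinder $\mathbf C$ in a ball $B$ centred on $L$, by sheets away from $L$. Suppose that in $B$ the interfaces are stable and their singular sets are $\mathcal H^{n-2}$-null. Then $\mathbf C$ is Young, and $B$ contains Young points of $M_k$ for large $k$.*

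*Proof.* We adapt the slicing argument of [SS]. Fix $\tau$ small compared with $\sin\theta$ and with the non-zero $\sin\alpha_i$. The tube $\{\rho<\delta\}$ carries area at most $C\delta$. So in a smaller ball, Lemma 4.2(a) gives
$$\int_{M_k\cap\{\rho<\delta\}\cap\{F_0>\tau\}}(1+|A|)\le C_\tau\delta^{1/2}.$$

For a.e. $y$, the half-disc $\{\rho\le\delta\}\times\{y\}$ misses the singular set. By Sard's theorem, it is also transversal to the sheets and to $\partial M_k$. (Near grazing points transversality is automatic.) The slice then consists of compact $C^1$ curves, which can end only on $\{\rho=\delta\}$ or at Young points. If $\delta$ is small, the coarea formula provides such a slice in which $\nu$ has total variation less than $\tau$ on $\{F_0>\tau\}$.

Follow inwards the curve that starts on a sheet with $0<\alpha_i<\pi$. Its normal varies by less than $\tau$, so the curve is almost straight. It must therefore end at a Young point, within $C\tau\delta$ of the centre. Since $\tau$ is arbitrary, the limit normal of this sheet satisfies Young's law.

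Suppose that some $\alpha_i$ equals $0$ or $\pi$. Along the corresponding curve $F_0\le2\tau$, so this curve contains no Young point, and it crosses the half-disc almost horizontally. It must then meet the previous curve. They cannot meet in $\Omega$, where sheets through one point are tangent. They cannot meet at the Young endpoint either. This is a contradiction. ∎

Put $Z_k=\{p\in S:\Theta_k(p)\ge\Theta_0\}$, which is a closed set. **For the rest of this section and in Section 7, $\mathbf C$ is a non-flat cylinder of density $\Theta_0$ that either is not Young or has $N=1$.**

**Lemma 6.2.** *Let an admissible sequence converge to $\mathbf C$ in a ball $B$ centred on $L$. Then:*

(A) *the convergence is by sheets in $B\setminus L$;*

(B) *$Z_k$ converges to $L$ locally in $B$, in the Hausdorff sense.*

*Proof.* Since $\mathbf C$ is not flat, its density on $S\setminus L$ is less than $\Theta_0$. Then (A) follows from (R2) and Proposition 4.3. By upper semicontinuity, $Z_k$ accumulates only on $L$.

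Suppose that, along a subsequence, $Z_k$ misses a ball centred on $L$. In that ball the interfaces are stable, and their singular sets are $\mathcal H^{n-2}$-null by (R1) and Lemma 5.2. By Lemma 6.1, $\mathbf C$ is Young, so $N=1$ and $\Theta_0=\Theta_1$. The same lemma gives a Young point in the ball. Its density is at least $\Theta_1$, which is a contradiction. ∎

## 7 Ruling out non-Young cylinders by first variation

**Lemma 7.1.** *Let an admissible sequence converge to $\mathbf C$ in $B_{10}$, with $0\in Z_k$ and $\mathsf g_k(0)=\delta$. Let $\varepsilon_k\to0$ be positive numbers such that $\Lambda_k\le\varepsilon_k^4$ and*
$$\Theta_k(q,100)\le\Theta_0+\varepsilon_k^2\qquad\text{for all }q\in Z_k\cap B_{10}.$$
*Then, with $C$ depending only on $\mathbf C$,*
$$\limsup_{k\to\infty}\varepsilon_k^{-2}\big(\Theta_k(0,s)-\Theta_0\big)\le Cs^2\qquad\text{for all }s\in(0,1).$$

*Proof.* We omit the index $k$ and pass to subsequences freely.

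*Step 1: the scales above $\varepsilon$.* By (3.3), for $q\in Z\cap B_{10}$ and $r\le20$,
$$\int_{M\cap B_r(q)}\big((x-q)\cdot\nu\big)^2\le C\varepsilon^2r^{n+2}. \tag{7.1}$$
Fix $\psi\in C^1_c(B_{10})$. By (3.2) and the Cauchy–Schwarz inequality, $\int\psi\,d\|V_{q,r}\|$ changes by at most $C_\psi\varepsilon$ when $r\le1$ is halved. Since $\varepsilon|\log\varepsilon|\to0$, and $Z$ approaches $L$,
$$V_{q,r}\to\mathbf C\ \text{ in }B_4\quad\text{for all choices of }q=q_k\in Z\cap B_5,\ \ r=r_k\in[\varepsilon,1]. \tag{7.2}$$
So Lemma 6.2 applies to all these rescalings.

*Step 2: the axis and the sheets.* By (B), there are $n-1$ points of $Z$ converging to an orthonormal basis of $L$. After a horizontal rotation tending to the identity, they lie in $L$. Compare (7.1) at these points with (7.1) at $0$. This gives the first bound in
$$\int_{M\cap B_{10}}|\nu''|^2\le C\varepsilon^2,\qquad|q_1|\le C\varepsilon\quad\text{for }q\in Z\cap B_5. \tag{7.3}$$
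The second bound follows by comparing (7.1) at $q$ and at $0$, since $\int_{M\cap B_1}\nu_1^2\ge c>0$.

Conversely, every point of $L\cap B_4$ lies within $O(\varepsilon)$ of $Z$. Otherwise let $r$ be its distance from $Z$, attained at $q$, with $r/\varepsilon\to\infty$. By (7.3), the sequence $V_{q,r}$ would violate (B).

Now apply (A) to the rescalings (7.2) with $r\ge\varepsilon^{3/4}$, and to $V$ itself. In $B_3\cap\{\rho\ge\varepsilon^{3/4}\}$ we find that $\sigma\chi_W=\sigma\chi_\pm$, and that $\mathbf M$ is the sum of exactly $N$ ordered graphs $\varphi=\varphi_i(\rho,y)$. Moreover $\varphi_i\to\alpha_i$ and $\rho D\varphi_i\to0$ uniformly.

The area element of such a graph is $J=(1+\rho^2|D\varphi_i|^2)^{1/2}$, and
$$\pm J\nu=e_\varphi-\rho\,\partial_\rho\varphi_i\,e_\rho-\rho D_y\varphi_i. \tag{7.4}$$

*Step 3: no concentration at the axis.* Fix a small $\delta>0$. Cover $B_2\cap\{\rho<\delta\}$ by $C\delta^{1-n}$ balls of radius $3\delta$ with bounded overlap, centred at points $q=(q_1,\bar y,0)\in Z$. In each of them
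$$z\cdot\nu=(x-q)\cdot\nu+q_1\nu_1-(y-\bar y)\cdot\nu''.$$
Summing, and using (7.1) and (7.3), we get for large $k$
$$\int_{M\cap B_2\cap\{\rho<\delta\}}(z\cdot\nu)^2\le C\delta\varepsilon^2. \tag{7.5}$$

*Step 4: the blow-up.* Let $B_r^+$ denote half-balls in $\{(\rho,y):\rho>0\}$. By (7.1), (7.3) and (7.4), $D\varphi_i=O(\varepsilon)$ in $L^2_{\rm loc}(B_3^+)$. The Euclidean mean curvature of the sheets is $O(\Lambda)$ in $L^{2n}_{\rm loc}$.

Let $\bar\alpha_i$ be the mean of $\varphi_i$ on a fixed interior ball. By elliptic estimates,
$$\rho(\varphi_i-\bar\alpha_i)/\varepsilon\to v_i\quad\text{in }C^1_{\rm loc}(B_3^+).$$
The limits $v_i$ are harmonic, with interior bounds that depend only on $\mathbf C$.

Given $|\bar y|<2$, choose points $q\in Z$ tending to $(0,\bar y,0)$, and let $\xi(\bar y)$ be a limit of $q_1/\varepsilon$. Then $|\xi|\le C$. Put $t=|(\rho,y-\bar y)|$ and $\tilde v_i=v_i+\xi(\bar y)\sin\alpha_i$. By (7.4), $(x-q)\cdot\nu/\varepsilon$ converges to $\mp(t\partial_t\tilde v_i-\tilde v_i)$. So (7.1) gives
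$$\int_{\{t<r\}}\big(t^2\partial_t(\tilde v_i/t)\big)^2\le Cr^{n+2}.$$
Hence the $L^2$-norm of $\tilde v_i/t$ over the directions $\{\rho\ge t/2\}$ changes by at most $C$ when $t$ is halved. Interior estimates now give, for $\rho<1/4$,
$$|v_i(\rho,y)+\xi(y)\sin\alpha_i|+\rho|Dv_i(\rho,y)|\le C\rho|\log\rho| .$$
Thus $v_i\in H^1(B_2^+)$ is continuous up to $\rho=0$, with boundary values $-\xi\sin\alpha_i$. Since some $\sin\alpha_i\ne0$, the function $\xi$ does not depend on the choices made. In particular $\xi(0)=0$.

*Step 5: the boundary condition.* Use (3.1) with $X=\zeta(\rho,y)e_1$. Here $\zeta$ is supported in $B_2$, is independent of $\rho$ for small $\rho$, and satisfies $\int\zeta(0,y)\,dy=0$.

In a thin tube $\{\rho<\delta\}$ we have $|\operatorname{div}_MX|\le C|\nu''|$, so the tube contributes at most $C\varepsilon\sqrt\delta$. Outside the tube, (7.4) gives on the $i$-th sheet
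$$J\operatorname{div}_MX=\cos\bar\alpha_i\,\partial_\rho\zeta-\varepsilon\sin\alpha_i\,Dv_i\cdot D\zeta+o(\varepsilon).$$
The first term integrates to zero, and so does the contribution of $(1+\sigma\chi_W)|S|$. Divide by $\varepsilon$, let $k\to\infty$, and then let $\delta\to0$. For $\bar v=\sum_i\sin\alpha_i\,v_i$ we obtain
$$\int D\bar v\cdot D\zeta=0 .$$

Thus $\bar v$ has constant Neumann data, and it is smooth up to the boundary by reflection. Then $\xi=-\bar v(0,\cdot)/\sum_i\sin^2\alpha_i$ is smooth. Consequently $\|v_i\|_{C^2(B_1^+)}\le C$ for all $i$.

A further horizontal rotation, by an angle at most $C\varepsilon$, preserves (7.3) and subtracts from $\xi$ its linear part. So we may assume $D\xi(0)=0$. Then $v_i(0)=0$ and $D_yv_i(0)=0$, and therefore
$$|\rho\,\partial_\rho v_i-v_i|+s|D_yv_i|\le Cs^2\quad\text{in }B_s^+. \tag{7.6}$$

*Step 6: the density ratio.* Let $\Phi_s=s^{-n}\Phi(x/s)$, and write $D\Phi_s=-\omega x$. The function $\omega$ is radial, and $0\le\omega\le Cs^{-n-2}$. Following [Si], use (3.1) with the tangential field $\Phi_sz$, whose divergence is
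$$\Phi_s(1+|\nu''|^2)-\omega\big(\rho^2-(z\cdot\nu)(x\cdot\nu)\big).$$
For $\mathbf C$ the same computation gives $\Theta_0=\int\omega\rho^2\,d\|\mathbf C\|$. Hence
$$\Theta(0,s)-\Theta_0\le\int\omega\rho^2\,d(\|V\|-\|\mathbf C\|)+\int_M\omega|z\cdot\nu||x\cdot\nu|+O(\Lambda).$$

The tube $\{\rho<\varepsilon^{3/4}\}$ contributes $O(\varepsilon^{9/4})=o(\varepsilon^2)$ to the first integral. By Step 2, the rest of that integral equals $\sum_i\int\omega\rho^2(J-1)\,d\rho\,dy$. By (7.4),
$$\rho^2(J-1)\le J\big((z\cdot\nu)^2+\rho^2|\nu''|^2\big).$$
Therefore
$$\Theta(0,s)-\Theta_0\le Cs^{-n-2}\int_{M\cap B_s}\Big((z\cdot\nu)^2+\rho^2|\nu''|^2+|z\cdot\nu||x\cdot\nu|\Big)+o(\varepsilon^2).$$
By (7.1), (7.3) and (7.5), the region $\{\rho<\delta\}$ contributes at most $C\sqrt\delta\,\varepsilon^2$ to the last integral. Elsewhere, $z\cdot\nu/\varepsilon\to\mp(\rho\partial_\rho v_i-v_i)$ and $\nu''/\varepsilon\to\mp D_yv_i$ uniformly. The lemma now follows from (7.6) on letting $\delta\to0$. ∎

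**Proposition 7.2.** *Let an admissible sequence converge to $\mathbf C$. There is $\gamma>0$ such that the following holds on each bounded set, for large $k$. The set $Z_k$ is a $C^{1,\gamma}$ graph over $L$, and all points outside it are regular. The varifold $\mathbf M_k$ is a sum of $N$ half-discs with boundary $Z_k$, which converge in $C^{1,\gamma}$ to the half-hyperplanes $\{\varphi=\alpha_i\}$.*

*Proof.* By scaling, it suffices to work in $B_1$. Fix $\vartheta<1/100$ with $C(100\vartheta)^2\le1/8$, where $C$ is the constant of Lemma 7.1. Let $\delta_k\to0$ sufficiently slowly. We claim that, for large $k$ and all $j\ge0$,
$$\Theta_k(q,100\vartheta^j)\le\Theta_0+4^{-j}\delta_k^2\qquad\text{for }q\in Z_k\cap B_{10+40\vartheta^j}. \tag{7.7}$$

For $j=0$ this follows from the convergence to $\mathbf C$. Suppose that, along a subsequence, it first fails at $j_k+1$, at a point $p_k$. By (3.2) and (3.3), for $\psi\in C^1_c(B_{10})$, the integral $\int\psi\,d\|(V_k)_{p_k,r}\|$ varies by at most $C_\psi\sum_j2^{-j}\delta_k$ as $r$ ranges over $[\vartheta^{j_k},1]$. So $(V_k)_{p_k,\vartheta^{j_k}}\to\mathbf C$ in $B_{10}$. This sequence satisfies the hypotheses of Lemma 7.1 with $\varepsilon_k=2^{-j_k}\delta_k$. Taking $s=100\vartheta$ gives a contradiction, and (7.7) is proved.

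The same summation shows that $(V_k)_{q,r}\to\mathbf C$ in $B_{10}$, uniformly in $q\in Z_k\cap B_5$ and $r\le1$. Hence (A) and (B) hold uniformly at all these points and scales.

By (B), $Z_k$ lies in a graph over $L$ with small Lipschitz constant. It projects onto $L\cap B_4$, since otherwise we could rescale at a point whose projection is nearest to a missing one and contradict (B). By (A), the complement of $Z_k$ is regular, and there $\mathbf M_k$ consists of $N$ ordered sheets whose tangent planes are close to those of $\mathbf C$.

Define $\gamma$ by $\vartheta^\gamma=1/2$. At the point $q$ and the scale $r$, apply (7.3) and the interior estimates of Step 4, with $\varepsilon=C\delta_kr^\gamma$. They show that $Z_k\cap B_r(q)$ lies within $C\delta_kr^{1+\gamma}$ of an $(n-1)$-plane through $q$. They also show that the normal of each sheet oscillates by at most $C\delta_kr^\gamma$ on the part of $B_{2r}(q)$ at distance at least $r/10$ from that plane. Summing over dyadic scales gives the $C^{1,\gamma}$ statements. ∎

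If $\mathbf C$ were not Young, Proposition 7.2 would produce an edge. Together with the inductive hypothesis, this proves:

**(R3)** Every cylinder of density at most $\Theta_0$ that is the limit of an admissible sequence is flat or Young.

If $N=1$, Proposition 7.2 gives a single $C^{1,\gamma}$ half-disc. By (2.1) it solves the conormal boundary problem that expresses Young's law. Elliptic regularity then proves Proposition 5.3 in this case.

## 8 Sheeting near flat and Young cylinders

Let $F$ be $F_0$ or $F_1$. Define
$$\mathcal T(p,r)=\min\int\Phi F^2\,d\|\mathbf M_{p,r}\|,$$
where the minimum is over horizontal rotations of the frame, and $\nu=e_{n+1}$ on $m|S|$. For the limit of a sequence, we define $\mathcal T$ from a subsequential limit of the measures $(x,\nu)_\#\|\mathbf M_k\|$.

**Lemma 8.1.** *There is $\varepsilon_0>0$ with the following property. Let $V$ be the limit of an admissible sequence, with $\Theta(0,R)\le\Theta_0$ and $\mathcal T(0,R)\le\varepsilon_0$ for all $R\ge1$. Then $\mathcal T(0,1)=0$.*

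*Proof.* By monotonicity, all wall points of $V$ have density at most $\Theta_0$. Those with density $\Theta_0$, if there are any, form the spine of a translated cone.

Suppose first that this spine has dimension at least $n-2$. By Lemma 5.2 and (R3), $V$ is a translate of a flat or Young cylinder. For these, either $\mathcal T$ vanishes identically or $\lim_{R\to\infty}\mathcal T(0,R)\ge c(n,\sigma)>0$. So the claim holds.

Otherwise, by Lemma 5.2, (R2) and Proposition 4.3, there is a closed set $\Sigma$ of dimension at most $n-3$ outside which the convergence is by sheets and the wall densities are less than $\Theta_0$. Let $M_\infty$ be the limit hypersurface in $\Omega$. By the maximum principle, a limit of graphs over the wall either lies in $S$ or is disjoint from it. Hence $\overline M_\infty$ meets $S\setminus\Sigma$ only at Young points. Stability passes to the limit, so $M_\infty$ is stable.

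Apply Lemma 4.2(b) to $M_\infty$ at scales $R\to\infty$. For any prescribed $\tau>0$, if $\varepsilon_0$ is small, we get $F\le\tau$ on all of $M_\infty$, after a horizontal rotation.

*Case $F=F_0$.* There are no Young points, so $M_\infty$ is a stable minimal hypersurface in all of $\mathbb R^{n+1}$, with singular set in $\Sigma$. Corollary 4.4, applied on arbitrarily large balls, shows that it is a union of hyperplanes. They lie in a half-space, so they are horizontal, and $\mathcal T=0$.

*Case $F=F_1$.* By Corollary 4.4, $M_\infty$ is smooth in $\Omega$. Also $|\nu_1|\ge\frac12\sin\theta$. So the projection along $e_1$ is a covering of an open half-space. Each component is therefore an entire Lipschitz graph $x_1=f(y,x_{n+1})$.

Young's law holds outside a closed $\mathcal H^{n-1}$-null set. Hence $f$ is a weak solution of the minimal surface equation with constant conormal data. The difference between $f$ and any $y$-translate of $f$ is a bounded solution of a uniformly elliptic equation with zero conormal data. By reflection and the De Giorgi–Moser theorem, it is constant. Thus $f$ is affine in $y$, and the equation then shows that $f$ is affine.

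So $M_\infty$ is a union of half-hyperplanes satisfying Young's law. They do not cross, so their boundaries are parallel, and $F_1=0$ on $M_\infty$ after a rotation. Finally, the number of sheets collapsing onto the wall is locally constant on the connected set $S\setminus\Sigma$. On such sheets $F_1\ge c>0$, so there are none if $\varepsilon_0$ is small. ∎

Define the *defect* on $M$ to be $\mathfrak d=F_0$ in the flat case, and $\mathfrak d=|\nu_{n+1}-\cos\theta|$ in the Young case.

**Lemma 8.2.** *Let an admissible sequence converge to a flat or Young cylinder of density at most $\Theta_0$, and let $R>0$. Then:*

(a) *for large $k$, $M_k$ has no singular points in $\Omega\cap B_R$, and $\sup_{M_k\cap B_R}\mathfrak d\to0$;*

(b) *for large $k$ and every $\tau>0$, the compact set*
$$K_\tau=\Big\{p\in S\cap\overline M_k\cap\overline B_R:\ \limsup_{M_k\ni x\to p}\mathfrak d(x)\ge\tau\Big\}$$
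*is $\mathcal H^{n-2}$-null.*

*Proof.* (a) Take $F=F_0$ in the flat case and $F=F_1$ in the Young case. We claim that $\mathcal T_k(p,r)\to0$ uniformly for $p\in S\cap B_R$ and $r\le4R$.

This is clear for $r$ bounded away from $0$. So if the claim fails, there are $\varepsilon\in(0,\varepsilon_0]$, points $p_k$ and scales $r_k\to0$ with
$$\mathcal T_k(p_k,r_k)=\varepsilon,\qquad\mathcal T_k(p_k,r)\le\varepsilon\quad\text{for }r_k\le r\le4R .$$
A limit of $(V_k)_{p_k,r_k}$ has density ratios at most $\Theta_0$ by monotonicity. It contradicts Lemma 8.1, and the claim follows. Now apply Corollary 4.4 in the balls $B_{d(x)/2}(x)$.

(b) For large $k$, every cylindrical tangent cone of $V_k$ at a point $p\in S\cap\overline B_R$ has density at most $\Theta_0$. This follows from upper semicontinuity and Lemma 5.1. By (R3), such a cone is flat or Young.

Apply (a) to the blow-up sequence at $p$. As $x\to p$ in $M_k$, either $F_0\to0$ or $\nu_{n+1}\to\cos\theta$. By (a) for the original sequence, only the alternative $\mathfrak d\to0$ is possible. Now use Lemma 5.2. ∎

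*Proof of Proposition 5.3.* By (R3), $\mathbf C$ is flat or Young. We work in a large fixed ball, with $k$ large, and omit the index.

*Flat case.* For $x'\in S$, list the heights of the points of $M$ above $x'$, with multiplicity, as $u_1\ge u_2\ge\cdots$. If the list is finite, complete it with zeros. By Lemma 8.2(a), any sheet can be continued along a segment, with small slope, until it reaches the wall. So each $u_i$ is Lipschitz. On $\{u_i>0\}$ it is a smooth solution of the prescribed mean curvature equation.

On that set, a derivative $v=\pm\partial_ju_i$ solves a uniformly elliptic equation $\operatorname{div}(aDv)=\operatorname{div}b$ with $b$ bounded. If $\zeta$ vanishes near $K_{\tau/2}$, then $(v-\tau)_+\zeta^2$ has compact support in $\{u_i>0\}$. Testing with it gives
$$\int|D(v-\tau)_+|^2\zeta^2\le C\int|D\zeta|^2+\zeta^2,$$
with $C$ independent of $\tau$.

The set $K_{\tau/2}$ has zero capacity. Letting $\tau\to0$, we find $u_i\in W^{2,2}_{\rm loc}$. Almost everywhere on $\{u_i=0\}$, the graph has the mean curvature of $S$. So its mean curvature is bounded and tends to $0$ with $k$. Hence $u_i\to0$ in $W^{2,2n}_{\rm loc}$.

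Let $M^i$ be the part of the graph of $u_i$ in $\Omega$. For tangential $X$, the divergence theorem on the whole graph and on $S$ gives
$$\int_{M^i}\big(\operatorname{div}_MX+hX\cdot\nu\big)=\int_{\{u_i>0\}}\operatorname{div}_SX .$$
We may sum over $i$, because the total area is finite. Comparing with (2.1), we find that
$$m+\sigma\chi_W+\sum_i\chi_{\{u_i>0\}}\quad\text{is a.e. constant.}$$
Since $|\sigma|<1$, both $\sigma\chi_W$ and the integer $j=m+\sum_i\chi_{\{u_i>0\}}$ are constant. Therefore $u_i\equiv0$ for $i>j$, and $\mathbf M$ is the sum of the graphs of $u_1,\dots,u_j$.

*Young case.* The case $N=1$ was settled in Section 7. So let $N\ge2$, in which case $\Theta_1<\Theta_0$.

By Lemma 8.2(a), $|\nabla d|\ge\frac12\sin\theta$ on $M$. The flow of $\nabla d/|\nabla d|^2$ therefore carries each point of $M\cap B_R$, within $B_{CR}$, to height $R$. There it lies on one of the $N$ smoothly converging sheets, and the index of that sheet is locally constant. We apply this at two radii $R\ll R'$. It shows that $M\cap B_R$ is covered by $N$ distinct components $M^1,\dots,M^N$ of $M\cap B_{R'}$, one for each sheet.

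Each $M^i$ bounds, modulo $2$, a set $E^i$ in the simply connected domain $\Omega\cap B_{R'}$. Since $M^i$ is connected, we can choose $E^i$ so that $\nu$ is its outer normal. Thus $(M^i,E^i,0)$ is an interface. We claim that it is stationary in $B_R$.

Let $S_t=\{d=t\}$ and $\Gamma_t=M^i\cap S_t$. Write $\nu=F_0\bar\nu+\nu_{n+1}e_{n+1}$. The outer conormal of $M^i\cap\{d>t\}$ is $\nu_{n+1}\bar\nu-F_0e_{n+1}$. Let $X$ be tangential, and let $X^\top$ be its projection onto $S_t$. The divergence theorem gives
$$\int_{M^i\cap\{d>t\}}\big(\operatorname{div}_MX+hX\cdot\nu\big)+\sigma\int_{E^i\cap S_t}\operatorname{div}_{S_t}X^\top=\int_{\Gamma_t}\Big((\nu_{n+1}-\cos\theta)X\cdot\bar\nu+O(t)\Big).$$

Average over $t\in(0,s)$ and let $s\to0$. The left side tends to the expression (2.1) for $M^i$. By the coarea formula, the average of the right side is bounded by
$$\frac Cs\int_{M\cap B_R\cap\{d<s\}}(\mathfrak d+s)|\nabla d|^2 .$$
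Cover $K_\tau$ by finitely many balls centred on $S$ with $\sum r_j^{n-1}<\tau$. Outside them $\mathfrak d\le2\tau$ when $s$ is small. By (3.4), the upper limit of the last expression is at most $C\tau$. Since $\tau$ is arbitrary, the claim follows.

Let $R\to\infty$ slowly with $k$. Then $(M^i_k,E^i_k,0)$ is a flattening sequence that converges to a cylinder with $N=1$. It has no edges, by Lemma 8.2(b). It is stable below $\Theta_1$, because this involves only interior test functions. By the inductive hypothesis at density $\Theta_1$, each $M^i_k$ is a smooth half-disc that satisfies Young's law and converges smoothly.

Finally, if $\sigma=0$, subtracting the first variations of the $M^i_k$ from (2.1) shows that $m_k$ is constant. It tends to $0$ in $L^1_{\rm loc}$, so it vanishes for large $k$. This completes the induction. ∎

## 9 Ruling out (c), (d), (e) and conclusion of the proofs

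*Proof of Theorem 2.* By Proposition 5.3, every wall point with a cylindrical tangent cone is regular. With Lemma 5.2 this gives the bound $n-3$.

By stratification, it remains to prove the following. Let a cone be the limit of a flattening sequence of stable interfaces without edges, and let its spine have dimension $n-j$ with $j<n_*$. Then it is a cylinder.

We use induction on $j$. The case $j\le2$ is Lemma 5.2, so let $j\ge3$. At wall points outside the spine, tangent cones have larger spines and are therefore cylinders. So the convergence there is by sheets. An interior singular point would generate a singular set of dimension at least $n-j+1>n-7$, which Proposition 4.3 excludes.

As in Lemma 8.1, the part of the cone in $\Omega$ is therefore $C_0\times\mathbb R^{n-j}$, where $C_0$ is a stable minimal capillary cone, smooth away from its vertex. By the theorem of [WZ] quoted in Section 2.3, its components are half-hyperplanes. They do not cross, so they share their boundary, and the cone is a cylinder. ∎

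*Proof of Theorem 3.* By [Wi, Theorem 18.1], a stationary integral varifold of codimension $1$ with stable regular part and no classical singularities is smoothly embedded outside a set of dimension at most $n-7$. This applies in $\Omega$.

In a coordinate half-ball, each component of the regular part separates, and so is two-sided. Repeat each component according to its multiplicity, and let $E$ be a set bounded modulo $2$ by the result. Let $m$ be the multiplicity of $\mathbf M$ on $S$. We obtain a stationary interface with $h=0$ and $\sigma=0$.

At a Young point the sheets are tangent and ordered, so they coincide by Hopf's boundary point lemma. Hence the interface is stable. At an edge the tangent half-hyperplanes cannot all be equal, since stationarity would then make them orthogonal to $S$. One of them is transversal to $S$, so an edge would be a classical singularity. Thus Theorem 2 applies, with $n_*=7$.

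If $m=0$, the graphs at a grazing point are smooth, minimal and ordered, and they touch. They coincide by the maximum principle. ∎

**Lemma 9.1.** *Let $E\subset\Omega\subset\mathbb R^3$ define a stationary interface with $M=\partial^*E\cap\Omega$ and $m=0$. At a point of type (c), (d) or (e), some bridging deformation satisfies*
$$\lim_{t\to0^+}t^{-2}\big(\mathcal F(E_t)-\mathcal F(E)\big)<0 .$$

*Proof.* The blow-up at the point is a cylinder with $N\ge2$, where a grazing sheet counts as two half-planes. The potential and the volume correction contribute $O(t^3)$. So the limit is the change of surface energy computed on the blow-up.

This change is at most $2\ell\Delta+4a$, where $\Delta$ is the change in the cross-section $[-1,1]\times[0,a]$ and $4a$ accounts for the two ends of the box. Since $\ell$ can be taken large, it suffices to arrange $\Delta<0$.

If $N\ge3$, take $a=1$. Adding the box and removing it each delete a length at least $N$. Together, the two operations create a length $4$ of new interface and change the wall energy by at most $2|\sigma|$. So the two values of $\Delta$ add up to at most $4+2|\sigma|-2N<0$, and one of them is negative.

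If $N=2$, the same phase touches the wall on both sides. By stationarity the angles are $\alpha$ and $\pi-\alpha$, with $0\le\alpha\le\pi/2$. If $\alpha>0$, take $a=\frac12\sin\alpha$ and fill the box with the phase that touches the wall. Then $\Delta=\cos\alpha-1<0$. If $\alpha=0$, take $a=1$ and fill the box with the other phase. Then $\Delta\le2|\sigma|-2<0$. ∎

*Proof of Theorem 1.* By [Be1, Theorem 2], $M=\partial^*E\cap\Omega$ is smooth and properly embedded in $\Omega$. The Lagrange multiplier argument of [Be1, Proposition 3.1], applied to flows of tangential fields, gives (2.1) with $h=g-\lambda$ for some $\lambda\in\mathbb R$. So $(M,E,0)$ is a stationary interface.

By Lemma 9.1 and (iii), there are no points of type (c), (d) or (e). In particular $M\cup\partial M$ is embedded. Every smooth $f$ with compact support in it and $\int_Mf=0$ is then the normal speed of a volume-preserving ambient deformation. By (i), $\mathcal Q(f)\ge0$ for such $f$.

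Suppose that $p\in S$ is singular. The support of any test function avoids $p$. If the interface were unstable in every neighbourhood of $p$, there would be two test functions with disjoint supports and $\mathcal Q<0$. A non-trivial combination of them has mean zero, which is a contradiction. So the interface is stable near $p$, and Theorem 2 shows that $p$ is regular.

Thus every point of $\overline M\cap S$ is regular. Since (d) and (e) do not occur, each of them is a Young point with exactly one sheet. ∎

## References

[Al1] W. K. Allard, *On the first variation of a varifold*, Ann. of Math. 95 (1972), 417–491.

[Al2] W. K. Allard, *An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled*, Proc. Sympos. Pure Math. 44 (1986), 1–28.

[Be1] C. Bellettini, *Embeddedness of liquid-vapour interfaces in stable equilibrium*, arXiv:2104.12198.

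[Be2] C. Bellettini, *Extensions of Schoen–Simon–Yau and Schoen–Simon theorems via iteration à la De Giorgi*, Invent. Math. 240 (2025).

[BLPS] C. Bellettini, M. M. Li, D. Parise, L. Sarnataro, *Regularity and compactness theory of stable free-boundary minimal hypersurfaces*, arXiv:2610.09596.

[BW] C. Bellettini, N. Wickramasekera, *Stable prescribed-mean-curvature integral varifolds of codimension 1: regularity and compactness*, arXiv:1902.09669.

[CEL] O. Chodosh, N. Edelen, C. Li, *Improved regularity for minimizing capillary hypersurfaces*, Ars Inven. Anal. (2025).

[DEGL] L. De Masi, N. Edelen, C. Gasparetto, C. Li, *Regularity of minimal surfaces with capillary boundary conditions*, arXiv:2405.20796.

[DHMSS] C. De Lellis, J. Hirsch, A. Marchese, L. Spolaor, S. Stuvard, *Area minimizing hypersurfaces modulo $p$: a geometric free-boundary problem*, arXiv:2105.08135.

[DM] G. De Philippis, F. Maggi, *Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law*, Arch. Ration. Mech. Anal. 216 (2015), 473–568.

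[Fi] R. Finn, *Equilibrium capillary surfaces*, Springer, 1986.

[GJ] M. Grüter, J. Jost, *Allard type regularity results for varifolds with free boundaries*, Ann. Scuola Norm. Sup. Pisa 13 (1986), 129–169.

[HS] D. Hoffman, J. Spruck, *Sobolev and isoperimetric inequalities for Riemannian submanifolds*, Comm. Pure Appl. Math. 27 (1974), 715–727.

[LZZ] C. Li, X. Zhou, J. J. Zhu, *Min-max theory for capillary surfaces*, arXiv:2111.09924.

[MS] J. H. Michael, L. Simon, *Sobolev and mean-value inequalities on generalized submanifolds of $\mathbb R^n$*, Comm. Pure Appl. Math. 26 (1973), 361–379.

[NV] A. Naber, D. Valtorta, *The singular structure and regularity of stationary varifolds*, J. Eur. Math. Soc. 22 (2020), 3305–3382.

[RS] A. Ros, R. Souam, *On stability of capillary surfaces in a ball*, Pacific J. Math. 178 (1997), 345–361.

[Si] L. Simon, *Cylindrical tangent cones and the singular set of minimal submanifolds*, J. Differential Geom. 38 (1993), 585–652.

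[SS] R. Schoen, L. Simon, *Regularity of stable minimal hypersurfaces*, Comm. Pure Appl. Math. 34 (1981), 741–797.

[Ta] J. E. Taylor, *Boundary regularity for solutions to various capillarity and free boundary problems*, Comm. Partial Differential Equations 2 (1977), 323–357.

[Wa] G. Wang, *Allard-type regularity for varifolds with prescribed contact angle*, arXiv:2403.17415.

[Wh] B. White, *Stratification of minimal surfaces, mean curvature flows, and harmonic maps*, J. Reine Angew. Math. 488 (1997), 1–35.

[Wi] N. Wickramasekera, *A general regularity theory for stable codimension 1 integral varifolds*, Ann. of Math. 179 (2014), 843–1007.

[WZ] G. Wang, X. Zhang, *Regularity of stable capillary minimal hypersurfaces*, arXiv:2605.20964.
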